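\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\V}{\mathbb V}
\newcommand{\G}{\mathbb G}
\newcommand{\K}{\mathbb K}
\newcommand{\F}{\mathbb F}
\newcommand{\e}{\mathbf e}

\title{Middle Convolution and Modular Embeddings\\ of Cocompact Fuchsian Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct infinitely many commensurability classes of cocompact Fuchsian groups which admit a modular embedding and are neither arithmetic nor commensurable with a triangle group. They are the monodromy groups of explicit Heun equations, obtained by middle convolution from a cubic pull-back of the hypergeometric equation.
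\end{abstract}

\noindent{\it Mathematics Subject Classification:} 20H10; 34M35; 14D07

\section{Introduction}

Let $t\neq 0,1$. In terms of its exponents, Heun's equation reads
\begin{gather}
\frac{d^2u}{dz^2}+\left(\frac{1-\theta_0}{z}+\frac{1-\theta_1}{z-1}+\frac{1-\theta_t}{z-t}\right)\frac{du}{dz}+\frac{\alpha\beta z-q}{z(z-1)(z-t)}\,u=0, \label{eq:Heun}
\end{gather}
where $\alpha+\beta=2-\theta_0-\theta_1-\theta_t$. We put $\theta_\infty=\alpha-\beta$. Suppose that $|\theta_p|=1/n_p$ for $p=0,1,t,\infty$, with integers $n_p\geq2$ such that $\sum 1/n_p<2$. For one value of the accessory parameter $q$, a ratio of two solutions then inverts the uniformization of the sphere with four cone points, and the projective monodromy group is a cocompact Fuchsian group of genus zero and signature $(n_0,n_1,n_t,n_\infty)$. This value of $q$ is seldom known.

A Fuchsian group has a \emph{modular embedding} if its traces are totally real algebraic integers and each of its unbounded Galois conjugates is linked to it by an equivariant holomorphic self-map of the disc (see Section~\ref{sec:unif}). Its quotient curve then maps to a quaternionic Shimura variety as a geodesic for the Kobayashi metric. Arithmetic groups have this property, and Cohen and Wolfart \cite{CW} proved it for triangle groups. Schmutz Schaller and Wolfart \cite{SW} asked whether there are examples of any other kind, and groups generated by reflections in quadrilaterals were examined for this purpose in \cite{SW,Ric}. A parallel conjecture of Chudnovsky and Chudnovsky \cite{CC} predicted that uniformizing equations with $G$-function solutions occur only for arithmetic groups and groups commensurable with triangle groups.

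Teichm\"uller curves supplied the first further examples (McMullen \cite{McM}, M\"oller \cite{Mol}, Bouw and M\"oller \cite{BM}). These curves always have cusps. The first cocompact examples were found by Stover \cite{Sto}, from totally geodesic curves on nonarithmetic quotients of the complex $2$-ball. Only finitely many commensurability classes of such quotients are known, and each quotient contains finitely many totally geodesic curves \cite{BFMS,BU}. To our knowledge, the following problem has remained open: \emph{are there infinitely many commensurability classes of cocompact Fuchsian groups with a modular embedding, besides those of arithmetic groups and triangle groups?}

Our tool is Katz's middle convolution \cite{Katz,DR}. Kazakov and Slavyanov \cite{KS} found an Euler integral which takes solutions of one Heun equation to solutions of another, and Takemura \cite{Tak} showed that it is the restriction of the middle convolution to special lines in the space of initial conditions of the sixth Painlev\'e equation. On these lines the convolution keeps the rank equal to two and creates no apparent singularity. It also preserves integrality and Hodge structures. We show that, for small exponents, these facts together force it to carry one uniformizing equation to another, along with the equivariant maps for all Galois conjugates. It need not preserve the property of being a pull-back of a hypergeometric equation, and so it can lead out of the class of triangle groups.

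In this paper we solve the problem in the affirmative by means of the equation
\begin{gather}
\frac{d^2u}{dz^2}+\left(\frac{1+x+3y}{z}+\frac{1+3x-y}{z-1}+\frac{1-x+3y}{z-9}\right)\frac{du}{dz}\nonumber\\
\qquad{}+\frac{(1+3x+3y)\{(1+2y)z-3(1+3x+y)\}}{z(z-1)(z-9)}\,u=0. \label{eq:main}
\end{gather}
Let $x>y>0$, and suppose that $x+3y$, $3x-y$, $|x-3y|$, $3x+y$ are reciprocals of integers greater than one. We prove that the projective monodromy group of equation~\eqref{eq:main} is a cocompact Fuchsian group with a modular embedding (Theorem~\ref{thm:family}). With finitely many possible exceptions, these groups are nonarithmetic, pairwise incommensurable, and incommensurable with all triangle groups (Theorem~\ref{thm:main}). One infinite series has the signatures $(7k,7k,35k,5k)$, $k\geq6$.

Several earlier constructions are close to ours. Pull-backs from the hypergeometric equation to Heun's equation with free parameters, including the cubic one used below, were classified by Vidunas and Filipuk \cite{VF}. Movasati and Reiter \cite{MR} produced lists of Heun equations of geometric origin, and Reiter \cite{Rei} applied the middle convolution to Lam\'e equations related to arithmetic Fuchsian groups. Ghazouani and Pirio \cite{GP} found hyperbolic cone metrics on the modular curves $Y_1(N)$ whose developing maps are ratios of elliptic hypergeometric integrals. Their metrics always have a cusp. For $N=6$ their angles are in the ratio $0:3:4:5$, which also occurs in equation~\eqref{eq:main} on the excluded line $x=3y$.

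The sections are arranged as follows. In Section~\ref{sec:MC} we identify the monodromy of the transformed Heun equation with a middle convolution. In Section~\ref{sec:Hodge} we recall how integrality and Hodge structures behave under this operation. In Section~\ref{sec:unif} we give a criterion for Heun's equation to define a group with a modular embedding, and in Section~\ref{sec:family} we apply it to equation~\eqref{eq:main}. Section~\ref{sec:comm} treats arithmeticity and commensurability. A count of ramification points needed there is deferred to the appendix.

\section{Middle convolution of Heun's equation}\label{sec:MC}

Put $U=\C\setminus\{0,1,t\}$ and $\e(s)=\exp(2\pi\sqrt{-1}s)$. Equation~\eqref{eq:Heun} is given by the operator $L=P\partial^2+Q\partial+R$, where
\begin{gather*}
P=z(z-1)(z-t),\qquad Q=P\sum_{p=0,1,t}\frac{1-\theta_p}{z-p},\qquad R=\alpha\beta z-q .
\end{gather*}
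For a constant $\kappa$, set
\begin{gather*}
\tilde L=P\partial^2+(Q-\kappa P')\partial+R-\kappa Q'+\tfrac12\kappa(\kappa+1)P''.
\end{gather*}
Let $L^*h=(Ph)''-(Qh)'+Rh$ be the adjoint of $L$. Expanding the coefficients of $L^*_w$ in powers of $z-w$, we find
\begin{gather}
\big(L_w^*-\tilde L_z\big)(z-w)^{\kappa-1}=-(\kappa+1-\alpha)(\kappa+1-\beta)(z-w)^{\kappa}. \label{eq:kernel}
\end{gather}
From now on $\kappa=\alpha-1$, so that the right-hand side vanishes. Then $\tilde L$ is a Heun operator with the parameters
\begin{gather}
\tilde\theta_p=\theta_p+\kappa\quad(p=0,1,t),\qquad \tilde\alpha=1-\kappa,\qquad \tilde\beta=\beta-\kappa,\qquad\tilde\theta_\infty=\theta_\infty-\kappa,\nonumber\\
\tilde q=q+\kappa\{Q'(0)+(\kappa+1)(t+1)\}. \label{eq:param}
\end{gather}
This is the transformation of \cite{KS} and \cite[Theorem~5.1]{Tak}. We need its effect on monodromy.

Let $\lambda=\e(\kappa)\neq1$, and let $\K_\lambda$ be the local system on $\{(z,w)\mid z\neq w\}$ generated by the branches of $(z-w)^{\kappa-1}$. Let $\LL$ be a local system on $U$. For $z\in U$ put $X_z=U\setminus\{z\}$, let $\iota\colon X_z\to\PP^1$ be the inclusion, and let $\F=\LL\otimes\K_\lambda$ on $X_z$. As $z$ varies, the spaces
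\begin{gather}
MC_\lambda(\LL)_z=H^1\big(\PP^1,\iota_*\F\big) \label{eq:MC}
\end{gather}
form a local system on $U$, the middle convolution of $\LL$.

\begin{proposition}[\cite{Katz}, see also \cite{DR}]\label{prop:Katz}
If $\LL$ is irreducible of rank at least two and $\lambda\neq1$, then $MC_\lambda(\LL)$ is irreducible.
\end{proposition}

Let $\LL$ and $\tilde\LL$ now be the local systems of solutions of $L$ and $\tilde L$. Assume that $\LL$ is irreducible and that
\begin{gather}
\theta_0,\ \theta_1,\ \theta_t,\ \theta_\infty,\ \kappa,\ \theta_0+\kappa\notin\Z. \label{eq:nonres}
\end{gather}
The sections of $\F$ are the branches of $v(w)(z-w)^{\kappa-1}$ with $Lv=0$. To a twisted cycle $C\in H_1(X_z,\F)$ we attach the function
\begin{gather}
I(C)(z)=\int_C v(w)(z-w)^{\kappa-1}\,dw . \label{eq:Euler}
\end{gather}
By equation~\eqref{eq:kernel} and integration by parts, $\tilde L I(C)=0$. Analytic continuation in $z$ corresponds to parallel transport of $C$. Hence $I$ is a morphism of local systems with values in $\tilde\LL$.

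For $p\in\{0,1,t,z,\infty\}$, let $\F^p$ be the space of sections of $\F$ which are single-valued around $p$. The monodromy around $w=z$ is the scalar $\lambda\neq1$, so $\F^z=0$ and $\F$ has neither invariants nor coinvariants. Poincar\'e duality $H_1(X_z,\F)\simeq H^1_c(X_z,\F)$ therefore gives an exact sequence
\begin{gather*}
0\longrightarrow\bigoplus_p\F^p\longrightarrow H_1(X_z,\F)\longrightarrow MC_\lambda(\LL)_z\longrightarrow0,
\end{gather*}
in which $\F^p$ is represented by a small circle around $p$. The middle term has dimension six, because $X_z$ has Euler characteristic $-3$.

By condition~\eqref{eq:nonres}, $\F^p$ has dimension one for $p=0,1,t,\infty$. For finite $p$ it is spanned by a function holomorphic at $p$. For $p=\infty$ it is spanned by a function of order $w^{-\alpha+\kappa-1}=w^{-2}$. In each case the integral over the small circle is zero. Thus $MC_\lambda(\LL)$ has rank two, and $I$ induces a morphism $MC_\lambda(\LL)\to\tilde\LL$.

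This morphism is not zero. Indeed, let $z$ be near $0$, let $v=w^{\theta_0}\sum c_nw^n$ with $c_0=1$, and let $C$ be the Pochhammer contour around $0$ and $z$. Up to a nonzero constant,
\begin{gather}
I(C)=(1-\e(\theta_0))(1-\e(\kappa))\frac{\Gamma(\theta_0+1)\Gamma(\kappa)}{\Gamma(\theta_0+\kappa+1)}\,
z^{\theta_0+\kappa}\sum_{n\geq0}\frac{(\theta_0+1)_n}{(\theta_0+\kappa+1)_n}\,c_nz^n, \label{eq:series}
\end{gather}
which is nonzero by condition~\eqref{eq:nonres}. Together with Proposition~\ref{prop:Katz}, this proves the following statement.

\begin{proposition}\label{prop:MCHeun}
If $\LL$ is irreducible and condition~\eqref{eq:nonres} holds, then the integral~\eqref{eq:Euler} induces an isomorphism $MC_{\e(\kappa)}(\LL)\simeq\tilde\LL$.
\end{proposition}

\section{Integral local systems and variations of Hodge structure}\label{sec:Hodge}

We call a local system \emph{of Hodge type} if it underlies a complex polarizable variation of Hodge structure (see \cite[Section~2.2]{Fed} for the definition). This property is preserved by duality, by pull-back under holomorphic maps, and by tensoring with unitary local systems of rank one. We use two known results.

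\begin{proposition}\label{prop:VHS}
$(i)$ {\rm (\cite[Corollary~8.1]{Sim}, \cite[Section~2.2]{Fed})} An irreducible local system of rank two on $\PP^1\setminus\{0,1,\infty\}$, whose local monodromies have eigenvalues of modulus one, is of Hodge type.

$(ii)$ {\rm (\cite[Proposition~3.1.1]{DS})} Let $\LL$ be an irreducible local system on $U$ of rank at least two and of Hodge type. If $|\lambda|=1$ and $\lambda\neq1$, then $MC_\lambda(\LL)$ is of Hodge type.
\end{proposition}

In rank two the notion is concrete. Let $\V$ be irreducible of rank two, let $u_1$, $u_2$ be a basis of its sections on the universal cover $\tilde U$, and define the monodromy $\rho$ by ${}^t(u_1,u_2)\circ\gamma=\rho(\gamma)\,{}^t(u_1,u_2)$. The group $U(1,1)$ of the form $|u_2|^2-|u_1|^2$ acts on the unit disc $\D$ by M\"obius transformations. A polarized variation on the dual of $\V$ either has a single Hodge type, or has a polarization of signature $(1,1)$ and is determined by its holomorphic Hodge line. Hence $\V$ is of Hodge type if and only if the basis can be chosen so that one of the following holds:
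\begin{itemize}
\item[(U)] $\rho$ takes values in $U(2)$.
\item[(H)] $\rho$ takes values in $U(1,1)$, and there is a holomorphic map $f\colon\tilde U\to\D$ with $f\circ\gamma=\rho(\gamma)\circ f$ for all $\gamma\in\pi_1(U)$.
\end{itemize}

For $\sigma\in\operatorname{Aut}(\C)$, let $\V^\sigma$ be the local system obtained by applying $\sigma$ to the monodromy matrices. We say that an irreducible local system $\V$ is \emph{of integral Hodge type} if it is obtained by extension of scalars from a local system of finitely generated modules over the ring of integers $O_E$ of a number field $E\subset\C$, and $\V^\sigma$ is of Hodge type for every $\sigma$.

Let $\LL$ have this property and let $\lambda\neq1$ be a root of unity, which we may assume to lie in $E$. The cohomology group~\eqref{eq:MC} can be formed with coefficients in $O_E$. It is then finitely generated, and it commutes with the flat extension $O_E\to\C$. Equation~\eqref{eq:MC} also shows that
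\begin{gather}
MC_\lambda(\LL)^\sigma\simeq MC_{\sigma(\lambda)}(\LL^\sigma). \label{eq:Galois}
\end{gather}
Propositions~\ref{prop:Katz} and~\ref{prop:VHS}~$(ii)$ now give the following.

\begin{proposition}\label{prop:IH}
If $\LL$ is of integral Hodge type and of rank at least two, and $\lambda\neq1$ is a root of unity, then $MC_\lambda(\LL)$ is of integral Hodge type.
\end{proposition}

\section{Uniformization by Heun's equation and modular embeddings}\label{sec:unif}

Let $\Gamma\subset PSU(1,1)$ be a lattice and $\hat\Gamma$ its preimage in $SU(1,1)$. We say that $\Gamma$ has a modular embedding if the following conditions hold (cf.\ \cite{SW,Sto}):
\begin{itemize}
\item[(M1)] The traces of $\hat\Gamma$ are algebraic integers and generate a totally real number field.
\item[(M2)] For every $\sigma\in\operatorname{Aut}(\C)$, the representation $\gamma\mapsto\sigma(\gamma)$ of $\hat\Gamma$ is conjugate either into $SU(2)$, or to a representation $\rho_\sigma$ into $SU(1,1)$ for which there is a holomorphic map $f_\sigma\colon\D\to\D$ with $f_\sigma\circ\gamma=\rho_\sigma(\gamma)\circ f_\sigma$.
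\end{itemize}
By (M1), $\hat\Gamma$ lies in the norm one group of an order in a quaternion algebra. That group acts on $\D^r$, where $r$ is the number of split real places, and the maps $f_\sigma$ are the components of an equivariant holomorphic embedding $\D\to\D^r$.

The next proposition is a form of the known link between maximal Higgs fields and uniformization (cf.\ \cite{Sim,VZ}). We give a direct proof. This is the step where the absence of apparent singularities is needed.

\begin{proposition}\label{prop:unif}
Suppose that $\theta_0$, $\theta_1$, $\theta_t$, $\theta_\infty$ are real non-integers with $\sum|\theta_p|<2$, and that the local system of solutions of equation~\eqref{eq:Heun} is irreducible and of Hodge type. Then case {\rm (H)} holds, and $f=u_1/u_2$.
\end{proposition}

\begin{proof}
In cases (U) and (H) respectively, put
\begin{gather*}
h=\log\big(|u_1|^2+|u_2|^2\big),\qquad h=\log\frac{|u_1-fu_2|^2}{1-|f|^2}.
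\end{gather*}
The function $h$ is single-valued on $U$, and it is subharmonic or identically $-\infty$.

In case (H), the number $-\log(1-|f|^2)$ is at most the hyperbolic distance from $0$ to $f$. By the Schwarz--Pick lemma, applied to the complete hyperbolic metric of $U$, it is $O(\log\log(1/|z-p|))$ in a sector at a finite singularity $p$, and $O(\log\log|z|)$ in a sector at infinity. In such sectors the solutions are $O(|z-p|^{\min(0,\theta_p)})$ and $O(|z|^{-\min(\alpha,\beta)})$. Set
\begin{gather*}
h_\varepsilon=h+\sum_{p=0,1,t}\{\varepsilon-2\min(0,\theta_p)\}\log|z-p|,\qquad\varepsilon>0 .
\end{gather*}
In both cases $h_\varepsilon\to-\infty$ at $z=0,1,t$. The relation between the exponents gives
\begin{gather*}
2\min(\alpha,\beta)+2\sum_{p=0,1,t}\min(0,\theta_p)=2-\sum_{p=0,1,t,\infty}|\theta_p|=:\delta>0 .
\end{gather*}
Thus $h_\varepsilon\leq(3\varepsilon-\delta+o(1))\log|z|$ as $z\to\infty$. If $3\varepsilon<\delta$, the maximum principle forces $h_\varepsilon\equiv-\infty$. This is impossible in case (U), and in case (H) it says that $u_1=fu_2$.
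\end{proof}

Assume in addition that $|\theta_p|=1/n_p$ with integers $n_p\geq2$. The Wronskian has no zero on $U$, so $f=u_1/u_2\colon\tilde U\to\D$ is locally biholomorphic and induces a hyperbolic metric on $U$. Near a singularity $p$ we have $f=M(\zeta^{1/n_p})$, with a local coordinate $\zeta$ and a M\"obius transformation $M$. The point $M(0)$ lies in $\overline\D$ and is fixed by a nontrivial element of finite order in $PSU(1,1)$, so it lies in $\D$. The metric therefore has a cone point of angle $2\pi/n_p$ at $p$, and it makes $\PP^1$ a closed hyperbolic orbifold with developing map $f$. Consequently the image $\Gamma$ of the projective monodromy $\bar\rho$ is a cocompact Fuchsian group, and $f$ identifies $\tilde U/\ker\bar\rho$ with the complement in $\D$ of the elliptic fixed points of $\Gamma$.

Suppose finally that the local system $\V$ of solutions is of integral Hodge type. If $\V^\sigma$ is in case (H), its equivariant map $\tilde U\to\D$ is invariant under $\ker\bar\rho$, because $\sigma$ takes scalar matrices to scalar matrices. It descends to a bounded holomorphic function on $\D$ minus a discrete set. By Riemann's extension theorem and the maximum principle it extends to an equivariant map $f_\sigma\colon\D\to\D$. This proves (M2).

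The elements of $\hat\Gamma$ are the matrices $\pm\rho(\gamma)/\sqrt{\det\rho(\gamma)}$. Since the exponents are rational, $\det\rho$ takes values in a finite group of roots of unity. Hence the traces of $\hat\Gamma$ are algebraic integers in a fixed number field, and by (M2) all their conjugates are real. This proves (M1), and we arrive at the following criterion.

\begin{theorem}\label{thm:criterion}
Suppose that $|\theta_p|=1/n_p$ with integers $n_p\geq2$ and $\sum1/n_p<2$, and that the local system of solutions of equation~\eqref{eq:Heun} is irreducible and of integral Hodge type. Then its projective monodromy group is conjugate to a cocompact Fuchsian group $\Gamma$ with a modular embedding, and $\D/\Gamma$ is the Riemann sphere with cone points of order $n_p$ at $p=0,1,t,\infty$.
\end{theorem}

\section{A two-parameter family of Heun's equations}\label{sec:family}

We now take $t=9$, and we let $(x,y)$ belong to the set
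\begin{gather*}
\mathcal D=\big\{(x,y)\in\Q^2\ \big|\ x>y>0,\ x\neq3y,\ 3x+y\leq\tfrac12\big\}.
\end{gather*}
On this set $x<1/6$ and $3(x+y)<3/4$. Let $\G(x,y)$ be the local system of solutions $g(s)$ of the hypergeometric equation with the Riemann scheme
\begin{gather*}
\left\{\begin{array}{ccc}s=0&s=1&s=\infty\\-x&1/3&-y\\x&2/3&y\end{array}\right\}.
\end{gather*}
One solution is $s^{-x}(1-s)^{1/3}\,{}_2F_1(A,A+2y;1-2x;s)$, where $A=\frac13-x-y$. We use the cubic map
\begin{gather*}
\varphi(z)=-\frac{z(z-9)^2}{27(z-1)^2},\qquad 1-\varphi(z)=\frac{(z+3)^3}{27(z-1)^2},
\end{gather*}
whose only critical points are $9$, $1$, $-3$, and we consider the functions
\begin{gather}
v(z)=z^{x}(z-1)^{2y}(z-9)^{2x}(z+3)^{-1}g(\varphi(z)). \label{eq:pull}
\end{gather}
At $z=-3$ they are holomorphic with exponents $0$, $1$, so this is an ordinary point of their differential equation. That equation is therefore Heun's equation with
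\begin{gather*}
\theta_0=2x,\qquad\theta_1=4y,\qquad\theta_9=4x,\qquad\alpha=1-3x-3y,\qquad\beta=1-3x-y,\qquad\theta_\infty=-2y .
\end{gather*}
Its holomorphic solution with $v(0)=1$ is $(1-z)^{-2A}\,{}_2F_1(A,A+2y;1-2x;\varphi(z))$. From $\varphi'(0)=-3$ we get
\begin{gather*}
q=9(1-2x)v'(0)=3(1-3x-3y)(1-x-3y).
\end{gather*}
Let $\LL(x,y)$ be the local system of solutions of this equation.

\begin{proposition}\label{prop:L}
$(i)$ The local system $\LL(x,y)$ is irreducible and of integral Hodge type.

$(ii)$ Let $Nx,Ny\in\Z$ and $\sigma(\e(1/N))=\e(j/N)$. If $(jx,jy)\in\mathcal D$, then $\LL(x,y)^\sigma\simeq\LL(jx,jy)$.
\end{proposition}

\begin{proof}
By equation~\eqref{eq:pull}, on $U\setminus\{-3\}$ we have
\begin{gather}
\LL(x,y)\simeq\varphi^*\G(x,y)\otimes\chi(x,y), \label{eq:tensor}
\end{gather}
where $\chi(x,y)$ is the local system of finite order generated by $z^x(z-1)^{2y}(z-9)^{2x}$. If $\varphi^*\G(x,y)$ had a subsystem of rank one, the product of its local monodromies would be $1$, and some number $\pm x\pm2x\pm y\pm2y$ would be an integer. Up to sign these numbers are $x\pm y$, $x\pm3y$, $3x\pm y$, $3(x\pm y)$. On $\mathcal D$ they are nonzero and of modulus less than one. Hence $\LL(x,y)$ and $\G(x,y)$ are irreducible.

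The local monodromies of $\G(x,y)$ have determinant one and traces $2\cos2\pi x$, $-1$, $2\cos2\pi y$. An irreducible pair in $SL_2(\C)$ is determined up to conjugacy by its traces and the trace of its product. So we may take
\begin{gather}
M_0=\begin{pmatrix}\e(x)&1\\0&\e(-x)\end{pmatrix},\qquad
M_\infty=\begin{pmatrix}\e(y)&0\\-1-2\cos2\pi(x+y)&\e(-y)\end{pmatrix} \label{eq:matrices}
\end{gather}
as the monodromies at $s=0$ and $s=\infty$. Equations~\eqref{eq:tensor} and~\eqref{eq:matrices} show that $\LL(x,y)$ is defined over $\Z[\e(1/N)]$, and they prove $(ii)$.

For any $\sigma$, the system $\G(x,y)^\sigma$ is of Hodge type by Proposition~\ref{prop:VHS}~$(i)$. Hence $\LL(x,y)^\sigma$ is of Hodge type on $U\setminus\{-3\}$. Its monodromy around $-3$ is trivial. In case (H) the map $f$ is therefore single-valued and bounded near the points above $-3$, and it extends across them with values in $\D$. This completes the proof of $(i)$.
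\end{proof}

We apply the transformation of Section~\ref{sec:MC} with $\kappa=\alpha-1=-3(x+y)$. Condition~\eqref{eq:nonres} holds on $\mathcal D$. Since $Q'(0)=-20+24x+36y$, equation~\eqref{eq:param} gives
\begin{gather*}
\tilde\theta_0=-(x+3y),\qquad\tilde\theta_1=-(3x-y),\qquad\tilde\theta_9=x-3y,\qquad\tilde\theta_\infty=3x+y,\\
\tilde\alpha=1+3x+3y,\qquad\tilde\beta=1+2y,\qquad\tilde q=3(1+3x+3y)(1+3x+y).
\end{gather*}
The transformed equation is thus equation~\eqref{eq:main}. By Proposition~\ref{prop:MCHeun}, its local system of solutions is
\begin{gather}
\V(x,y)\simeq MC_{\e(-3x-3y)}(\LL(x,y)), \label{eq:V}
\end{gather}
which is irreducible and of integral Hodge type by Propositions~\ref{prop:IH} and~\ref{prop:L}. Put $\vartheta_p=|\tilde\theta_p|$. From $x>y>0$ we obtain
\begin{gather}
0<\vartheta_9<\min(\vartheta_0,\vartheta_1),\qquad\max(\vartheta_0,\vartheta_1)<\vartheta_\infty\leq\tfrac12,\qquad\vartheta_\infty<2\vartheta_1 . \label{eq:order}
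\end{gather}
In particular $\sum\vartheta_p<2$.

We call $(x,y)\in\mathcal D$ \emph{admissible} if the four numbers $n_p=1/\vartheta_p$ are integers. Theorem~\ref{thm:criterion} then applies, and we obtain the following theorem.

\begin{theorem}\label{thm:family}
If $(x,y)$ is admissible, then the projective monodromy group of equation~\eqref{eq:main} is conjugate to a cocompact Fuchsian group $\Gamma(x,y)$ of genus zero and signature
\begin{gather*}
(n_0,n_1,n_9,n_\infty)=\left(\frac1{x+3y},\ \frac1{3x-y},\ \frac1{|x-3y|},\ \frac1{3x+y}\right),
\end{gather*}
and $\Gamma(x,y)$ has a modular embedding.
\end{theorem}

Every ratio $x:y=a:b$ with integers $a>b>0$, $a\neq3b$, is realized by infinitely many admissible pairs: take $(a/N,b/N)$, where $N$ is a large common multiple of $a\pm3b$ and $3a\pm b$. The table shows some examples, with $k\geq1$.
\begin{center}
\begin{tabular}{|c|c|}\hline
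$(x,y)$&$(n_0,n_1,n_9,n_\infty)$\\\hline
$(2,1)/(35k)$&$(7k,7k,35k,5k)$\\
$(11,3)/(180k)$&$(9k,6k,90k,5k)$\\
$(7,3)/(144k)$&$(9k,8k,72k,6k)$\\
$(5,1)/(112k)$&$(14k,8k,56k,7k)$\\\hline
\end{tabular}
\end{center}

\section{Arithmeticity and commensurability}\label{sec:comm}

Two Fuchsian groups are called commensurable if, after one of them is conjugated by an isometry of $\D$, they share a subgroup of finite index. Throughout this section $(x,y)$ is admissible and
\begin{gather}
n_\infty\geq26 . \label{eq:26}
\end{gather}
By equation~\eqref{eq:order}, $n_\infty$ is the smallest of the four orders and $n_1<2n_\infty$. Moreover
\begin{gather}
x=\frac16\left(\frac1{n_\infty}+\frac1{n_1}\right),\qquad y=\frac12\left(\frac1{n_\infty}-\frac1{n_1}\right). \label{eq:xy}
\end{gather}
Hence condition~\eqref{eq:26} excludes only finitely many admissible pairs. We use two classical results.

\begin{proposition}\label{prop:TM}
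Let $\Gamma$ be a lattice in $PSU(1,1)$.

$(i)$ {\rm (\cite{Take})} Suppose that $\Gamma$ is arithmetic and that $\sigma\in\operatorname{Aut}(\C)$ is not the identity on the field generated by the squares of the traces of $\hat\Gamma$. Then $\sigma(\operatorname{tr}\hat\Gamma)$ is bounded.

$(ii)$ {\rm (\cite[Chapter~IX]{Mar})} If $\Gamma$ is not arithmetic, then its commensurator in $PSU(1,1)$ is a Fuchsian group containing $\Gamma$ with finite index.
\end{proposition}

\begin{proposition}\label{prop:nonarith}
The group $\Gamma(x,y)$ is not arithmetic.
\end{proposition}

\begin{proof}
Write $n=n_\infty$. The product of the primes in $[5,n/2]$ exceeds $2n^2$. Indeed, it is at least $5005$ for $26\leq n\leq49$, and at least $85085$ for $50\leq n\leq87$. For $n\geq88$, Bertrand's postulate gives primes in $(n/8,n/4]$ and $(n/4,n/2]$, and together with $5$, $7$, $11$ their product exceeds $385n^2/32$. Since $n_1n<2n^2$, there is a prime $j$ with $5\leq j\leq n/2$ which does not divide $N=6n_1n$.

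By equation~\eqref{eq:xy}, $Nx$ and $Ny$ are integers. Choose $\sigma$ with $\sigma(\e(1/N))=\e(j/N)$. We have $j(3x+y)=j/n\leq1/2$, so $(jx,jy)\in\mathcal D$. Proposition~\ref{prop:L}~$(ii)$ and equations~\eqref{eq:Galois},~\eqref{eq:V} give
\begin{gather*}
\V(x,y)^\sigma\simeq\V(jx,jy).
\end{gather*}
By Proposition~\ref{prop:unif}, $\sigma(\hat\Gamma(x,y))$ is conjugate to an irreducible subgroup of $SU(1,1)$. Such a group is unbounded, since it fixes no point of $\D$. It spans $M_2(\C)$, on which the trace form is nondegenerate, so its traces are unbounded too.

On the other hand, the elliptic generator at $z=\infty$ has squared trace $2+2\cos(2\pi/n)$, and $\sigma$ sends this to the different number $2+2\cos(2\pi j/n)$. The claim follows from Proposition~\ref{prop:TM}~$(i)$.
\end{proof}

The next proposition is proved in the appendix.

\begin{proposition}\label{prop:max}
No Fuchsian group contains $\Gamma(x,y)$ properly.
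\end{proposition}

By Propositions~\ref{prop:TM}~$(ii)$, \ref{prop:nonarith} and~\ref{prop:max}, the group $\Gamma(x,y)$ is its own commensurator. Every group commensurable with it is thus conjugate to one of its subgroups of finite index.

Suppose that a subgroup of index $d$ were a triangle group. We would get a rational map of degree $d$ onto $\D/\Gamma(x,y)$, under which the four cone points have at least $2d+2$ preimages by the Riemann--Hurwitz formula. All but three of these preimages would have ramification index at least $26$. Then $2d+2\leq3+4d/26$, which is false for $d\geq1$.

If two of our groups are commensurable, then they are conjugate, and their orders $n_p$ agree up to permutation. By equation~\eqref{eq:order}, the only possible nontrivial permutation exchanges $\vartheta_0$ and $\vartheta_1$. The identity $5\vartheta_\infty=3\vartheta_0+4\vartheta_1$ shows that this can happen only when $\vartheta_0=\vartheta_1$. So the two parameter pairs coincide. We have proved our main result.

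\begin{theorem}\label{thm:main}
Let $(x,y)$ be admissible with $3x+y\leq1/26$. Then $\Gamma(x,y)$ is a maximal, nonarithmetic, cocompact Fuchsian group with a modular embedding, and it is not commensurable with any triangle group. Distinct pairs $(x,y)$ give incommensurable groups.

In particular, there are infinitely many commensurability classes of cocompact Fuchsian groups with a modular embedding which contain neither an arithmetic group nor a triangle group.
\end{theorem}

Note that the invariant trace field of $\Gamma(x,y)$ contains $\cos(2\pi/n_\infty)$, so its degree tends to infinity in the family. Our construction does not decide whether infinitely many such classes can share one trace field.

Note also that, for the family of Section~\ref{sec:family}, the series $\sum c_nz^n$ in equation~\eqref{eq:series} is an algebraic function times the pull-back of a Gauss series with rational parameters. It is therefore a $G$-function, and so is its Hadamard product with ${}_2F_1(1,1+2x;1-x-3y;z)$. The uniformizing equation~\eqref{eq:main} thus has a solution equal to $z^{-x-3y}$ times a $G$-function. Hence Theorem~\ref{thm:main} also gives infinitely many incommensurable cocompact counterexamples to the conjecture of \cite{CC}, all on the curve $\PP^1$ with the same marked points $0$, $1$, $9$, $\infty$.

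\appendix
\section{Appendix}

We prove Proposition~\ref{prop:max}. Suppose that $\Gamma=\Gamma(x,y)$ has index $d\geq2$ in a Fuchsian group $\Gamma'$. The quotient $\D/\Gamma'$ has genus zero, and we get a rational map $\psi\colon\D/\Gamma\to\D/\Gamma'$ of degree $d$. If a point of order $n\geq1$ lies over a point of order $l$, its ramification index is $l/n$. We call the images of $0$, $1$, $9$, $\infty$ \emph{marked}. Their orders are at least $26$.

The area of $\D/\Gamma$ divided by $2\pi$ is less than $2$, while that of $\D/\Gamma'$ is at least $1-\frac12-\frac13-\frac1{26}=\frac5{39}$. Hence $d\leq15<26$, and no point of order one lies over a marked point. The fibres of the marked points therefore form a partition of $\{0,1,9,\infty\}$. In the fibre of a marked point of order $l$ we have
\begin{gather}
\vartheta_p=e_p/l,\qquad\sum e_p=d, \label{eq:fibre}
\end{gather}
where the $e_p$ are the ramification indices.

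Let $r$ be the number of marked points, and let $S=\sum(1-1/l)$, the sum being taken over the unmarked cone points of $\D/\Gamma'$. The Riemann--Hurwitz formula reads $2d-2=(rd-4)+dS$, that is,
\begin{gather}
d\,(r-2+S)=2 . \label{eq:RH}
\end{gather}
If $S>0$ then $S\geq1/2$, and if $S>1$ then $S\geq7/6$. Since $d\geq2$, the value $r=4$ is impossible.

\emph{The case $r=3$.} Equation~\eqref{eq:RH} gives $d=2$. The deck involution of $\psi$ fixes two of the points $0$, $1$, $9$, $\infty$ and exchanges the other two, so one of their cross-ratios is $-1$. But these cross-ratios are $9$, $1/9$, $-8$, $-1/8$, $9/8$, $8/9$.

\emph{The case $r=2$.} Here $dS=2$, so $d\leq4$. Suppose first that one fibre has three points. Their ramification indices are $(1,1,1)$ or $(1,1,2)$, so two of the $\vartheta_p$ are equal, and a third is equal to them or twice as large. By equation~\eqref{eq:order} the equality must be $\vartheta_0=\vartheta_1$. Then $x=2y$ and $\vartheta_0:\vartheta_1:\vartheta_9:\vartheta_\infty=5:5:1:7$, a contradiction.

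Suppose next that both fibres have two points. By equation~\eqref{eq:fibre}, in each fibre the larger $\vartheta_p$ is $1$, $2$ or $3$ times the smaller. The inequalities $x>y>0$ imply
\begin{gather*}
1<\vartheta_\infty/\vartheta_1<2,\qquad1<\vartheta_\infty/\vartheta_0<3,\qquad\vartheta_\infty/\vartheta_9>2 .
\end{gather*}
So the fibre containing $\infty$ is either $\{\infty,0\}$ with $\vartheta_\infty=2\vartheta_0$, or $\{\infty,9\}$ with $\vartheta_\infty=3\vartheta_9$. In the first case $x=5y$, and the other fibre has the ratio $\vartheta_1/\vartheta_9=7$. In the second case $3x=4y$, and the other fibre has the ratio $\vartheta_0/\vartheta_1=13/9$. Neither ratio is allowed.

\emph{The case $r=1$.} Here $d(S-1)=2$, so $d\leq12$. All four numbers $l\vartheta_p$ are integers. Hence
\begin{gather*}
a=2lx=l(x+3y)+l(x-3y),\qquad b=2ly=l\vartheta_\infty-l\vartheta_1
\end{gather*}
are integers with $a>b>0$. They have the same parity, because $a+3b=2l\vartheta_0$. By equation~\eqref{eq:fibre},
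\begin{gather*}
12\geq d=l\sum_p\vartheta_p=3a+\max(a,3b)\geq4a .
\end{gather*}
This leaves only $(a,b)=(3,1)$, that is, $x=3y$, which is excluded from $\mathcal D$.

Every case is contradictory, and Proposition~\ref{prop:max} follows. \qed

\begin{thebibliography}{99}\small

\bibitem{BFMS} Bader U., Fisher D., Miller N., Stover M., Arithmeticity, superrigidity and totally geodesic submanifolds of $SU(1,n)$, {\it Invent. Math.} {\bf 233} (2023), 169--222.

\bibitem{BU} Baldi G., Ullmo E., Special subvarieties of non-arithmetic ball quotients and Hodge theory, {\it Ann. of Math.} {\bf 197} (2023), 159--220.

\bibitem{BM} Bouw I., M\"oller M., Differential equations associated with nonarithmetic Fuchsian groups, {\it J. Lond. Math. Soc.} {\bf 81} (2010), 65--90.

\bibitem{CC} Chudnovsky D.V., Chudnovsky G.V., Computer algebra in the service of mathematical physics and number theory, in Computers in Mathematics, Dekker, New York, 1990, 109--232.

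\bibitem{CW} Cohen P., Wolfart J., Modular embeddings for some non-arithmetic Fuchsian groups, {\it Acta Arith.} {\bf 56} (1990), 93--110.

\bibitem{DR} Dettweiler M., Reiter S., An algorithm of Katz and its application to the inverse Galois problem, {\it J. Symbolic Comput.} {\bf 30} (2000), 761--798.

\bibitem{DS} Dettweiler M., Sabbah C., Hodge theory of the middle convolution, {\it Publ. Res. Inst. Math. Sci.} {\bf 49} (2013), 761--800.

\bibitem{Fed} Fedorov R., Variations of Hodge structures for hypergeometric differential operators and parabolic Higgs bundles, {\it Int. Math. Res. Not.} {\bf 2018} (2018), 5583--5608, arXiv:1505.01704.

\bibitem{GP} Ghazouani S., Pirio L., Moduli spaces of flat tori and elliptic hypergeometric functions, {\it M\'em. Soc. Math. Fr.} {\bf 164} (2020).

\bibitem{Katz} Katz N.M., Rigid local systems, {\it Annals of Mathematics Studies}, Vol.~139, Princeton University Press, 1996.

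\bibitem{KS} Kazakov A.Ya., Slavyanov S.Yu., Integral relations for special functions of the Heun class, {\it Theoret. and Math. Phys.} {\bf 107} (1996), 733--739.

\bibitem{Mar} Margulis G.A., Discrete subgroups of semisimple Lie groups, Springer, Berlin, 1991.

\bibitem{McM} McMullen C.T., Billiards and Teichm\"uller curves on Hilbert modular surfaces, {\it J. Amer. Math. Soc.} {\bf 16} (2003), 857--885.

\bibitem{Mol} M\"oller M., Variations of Hodge structures of a Teichm\"uller curve, {\it J. Amer. Math. Soc.} {\bf 19} (2006), 327--344.

\bibitem{MR} Movasati H., Reiter S., Heun equations coming from geometry, {\it Bull. Braz. Math. Soc.} {\bf 43} (2012), 423--442.

\bibitem{Rei} Reiter S., Halphen's transform and middle convolution, preprint, 2009.

\bibitem{Ric} Ricker S., Symmetric Fuchsian quadrilateral groups and modular embeddings, {\it Q. J. Math.} {\bf 53} (2002), 75--86.

\bibitem{SW} Schmutz Schaller P., Wolfart J., Semi-arithmetic Fuchsian groups and modular embeddings, {\it J. London Math. Soc.} {\bf 61} (2000), 13--24.

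\bibitem{Sim} Simpson C.T., Harmonic bundles on noncompact curves, {\it J. Amer. Math. Soc.} {\bf 3} (1990), 713--770.

\bibitem{Sto} Stover M., Cocompact Fuchsian groups with a modular embedding, preprint, 2025.

\bibitem{Tak} Takemura K., Middle convolution and Heun's equation, {\it SIGMA} {\bf 5} (2009), 040.

\bibitem{Take} Takeuchi K., A characterization of arithmetic Fuchsian groups, {\it J. Math. Soc. Japan} {\bf 27} (1975), 600--612.

\bibitem{VF} Vidunas R., Filipuk G., Parametric transformations between the Heun and Gauss hypergeometric functions, {\it Funkcial. Ekvac.} {\bf 56} (2013), 271--321.

\bibitem{VZ} Viehweg E., Zuo K., A characterization of certain Shimura curves in the moduli stack of abelian varieties, {\it J. Differential Geom.} {\bf 66} (2004), 233--287.

\end{thebibliography}
\end{document}
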